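\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{mainthm}{Theorem}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{remark}
\newtheorem*{remark*}{Remark}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}

\newcommand{\bA}{\mathbb{A}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\Ql}{\overline{\mathbb{Q}}_\ell}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fv}{\mathfrak{v}}
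\newcommand{\fX}{\mathfrak{X}}
\newcommand{\hG}{\widehat{G}}
\newcommand{\hT}{\widehat{T}}
\newcommand{\ST}{\mu_{\mathrm{ST}}}
\newcommand{\Pl}{\mu_{\mathrm{Pl},m}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Bun}{Bun}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\IC}{IC}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\rk}{rk}

\title[Satake parameters over large constant fields]{On the distribution of Satake parameters of cusp forms over function fields with large constant field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the vertical Sato--Tate law in the $q$-aspect for cusp forms on a split simple adjoint group over a function field: as the constant field grows, the Satake parameters at any fixed rational points become independent and Haar distributed. The level is arbitrary. The characteristic, and either the genus or the number of points with at least Iwahori level, are assumed to be large in terms of the group. The main point is a rigidity theorem for measures on a compact group whose character moments are nonnegative integers.
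\end{abstract}
\maketitle

\section*{Introduction}

A \textsl{$q$-aspect family} of automorphic forms is obtained by fixing a curve over a finite field, a group and a level, and then extending the field of constants. Let $k=\bF_q$ have characteristic $p$, let $C$ be a smooth projective geometrically connected curve of genus $g$ over $k$, and let $G$ be a split simple group of adjoint type. A \textsl{level datum} consists of an effective divisor $D$ on $C$, a smooth connected closed subgroup $H$ of $\Res_{D/k}G$, and a multiplicative rank one local system $\cL$ on $H$. Let $k_m$ be the extension of $k$ of degree $m$, and let $\bA_m$ be the adele ring of $F_m=k_m(C)$. The integral points of $G(\bA_m)$ which reduce into $H(k_m)$ form a compact open subgroup $K_m$, and $\cL$ defines a character $\theta_m$ of $K_m$. We denote by $\cA_m$ the space of cusp forms on $G(F_m)\backslash G(\bA_m)$ which transform under $K_m$ by $\theta_m$, and by $\cF_m$ an orthonormal basis of $\cA_m$ consisting of Hecke eigenforms outside $D$. Each $f\in\cF_m$ has a Satake parameter $t_x(f)\in\hT/W$ at every $k$-point $x$ outside $D$, where $\hT$ is a maximal torus of the dual group $\hG$ and $W$ is the Weyl group. The vertical Sato--Tate problem asks whether, as $m\to\infty$, these parameters become equidistributed for the image $\ST$ of the Haar measure of a maximal compact subgroup of $\hG$.

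Over number fields, vertical Sato--Tate laws were proved for modular forms by Conrey--Duke--Farmer \cite{CDF} and Serre \cite{Serre}, and for a large class of groups by Shin--Templier \cite{ShT}. In that setting one lets the family grow faster than every power of the norm of the place, so that the identity term dominates the trace formula for each Hecke operator. In the $q$-aspect the size of the family is a \emph{fixed} power of the norm of the place, and this argument reaches only finitely many moments. For $\mathrm{GL}_n$, the size of the family was computed by Drinfeld \cite{Drinfeld} and Yu \cite{Yu} in the unramified case, and by Deligne--Flicker \cite{DF} under Steinberg conditions. The families above are essentially those of Sawin--Templier \cite{SaT}. Under a supercuspidal hypothesis on the level datum, they showed that the Hecke kernels are pure perverse sheaves, and deduced that every moment stays bounded as $m\to\infty$. As far as we know, the limiting distribution has been studied only for $\mathrm{PGL}_2$ on the projective line with four marked points, in work of Y.~Fu.

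Let $S$ be a set of $k$-points of $D$, possibly empty, at each of which the image of $H$ in $G$ lies in a Borel subgroup defined over $k$. Put
$$\kappa=2g-2+|S|,\qquad d=(g-1+\deg D)\dim G-\dim H.$$
We prove the following.

\begin{mainthm}\label{thm1} There are constants $p_0$ and $\kappa_0$, depending only on the root system of $G$, with the following property. Suppose that $p\geq p_0$ and $\kappa\geq\kappa_0$, and let $x_1,\dots,x_r$, $r\geq2$, be any distinct $k$-points of $C$ outside $D$. Then, as $m\to\infty$:
\begin{enumerate}
\item[\rm(i)] $|\cF_m|\sim|\pi_1(G)|\,q^{md}$, and the proportion of the $f\in\cF_m$ which are tempered at all places outside $D$ tends to $1$.
\item[\rm(ii)] For every bounded continuous function $u$ on $(\hT/W)^r$,
$$\frac1{|\cF_m|}\sum_{f\in\cF_m}u\bigl(t_{x_1}(f),\dots,t_{x_r}(f)\bigr)\longrightarrow\int u\,d\ST^{\otimes r}.$$
\end{enumerate}
\end{mainthm}

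\begin{remark*} The theorem covers every level datum, including $D=0$, on every curve of large genus, and Iwahori level at many points on any curve. Some lower bound on $\kappa$ is necessary. For instance, the hyperelliptic involution $\iota$ of a curve of genus two fixes every irreducible $\mathrm{SL}_2$-local system geometrically, so that $t_{\iota x}(f)=\pm t_x(f)$ for unramified cusp forms on $\mathrm{PGL}_2$. We do not determine the optimal bound: our $\kappa_0$ comes from a compactness argument. Nor do we treat small $p$ or obtain a rate of convergence.
\end{remark*}

We will not estimate the higher moments directly. We show that their limits along a suitable sequence are nonnegative integers, and then appeal to a statement about compact groups. Let $\Omega\subset\hT/W$ be the image of the maximal compact subgroup $\hT_c$ of $\hT$. For a dominant weight $\lambda$ of $\hG$, let $\chi_\lambda$ be the corresponding irreducible character, and for a tuple $\lambda=(\lambda_1,\dots,\lambda_r)$ put $\chi_\lambda(t)=\prod_i\chi_{\lambda_i}(t_i)$.

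\begin{mainthm}\label{thm2} There is a finite set $\Sigma$ of nonzero dominant weights of $\hG$ with the following property. Let $r\geq1$, and let $\mu$ be a probability measure on $\Omega^r$ such that
\begin{enumerate}
\item[\rm(i)] $\int\chi_\lambda\,d\mu$ is a nonnegative integer for every $\lambda=(\lambda_1,\dots,\lambda_r)$;
\item[\rm(ii)] $\int\chi_\lambda\,d\mu=0$ if one or two of the $\lambda_i$ lie in $\Sigma$ and the others are zero.
\end{enumerate}
Then $\mu=\ST^{\otimes r}$.
\end{mainthm}

For Haar measures of closed subgroups, rigidity results of this kind are due to Larsen \cite{Larsen}. Here $\mu$ is not assumed to come from a group, and the proof adapts the translation argument behind the idempotent theorems of Helson and Cohen (see \cite[Chapter 3]{Rudin}). The idea of expressing moments as inner products of perverse Hecke kernels is taken from \cite{SaT}. In place of a supercuspidal condition, we convolve at the points $x_i$ with the Iwahori--Whittaker sheaf of \cite{BGMRR}. This makes the kernels semiperverse at any level, and changes the spectral measure only by a weight which tends to $1$. The Ramanujan conjecture for $G$ is not used. The Eisenstein spectrum is removed at the very end, by means of a relation between Satake parameters at two places, as in Lindenstrauss--Venkatesh \cite{LV}.

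The paper is organized as follows. Section 1 collects what we need about Hecke operators and their spectral measures. In Section 2 we show that a general bundle has no automorphisms with few poles, which determines the low moments. Section 3 proves the integrality of all moments. In Section 4 we prove Theorem~\ref{thm2}, independently of the other sections, and then Theorem~\ref{thm1}.

\section{Preliminaries}

We fix a prime $\ell\neq p$ and an isomorphism $\Ql\cong\bC$, and write $q_m=q^m$. The symbols $O$ and $o$ refer to $m\to\infty$, with all other data fixed.

Let $R=\bC[\hT]^W$, with the conjugate linear involution which sends the character of a representation to the character of its dual. Since $\hG$ is simply connected, $R$ is a polynomial ring on the fundamental characters. Hence the homomorphisms $R\to\bC$ which carry the involution to complex conjugation form a real affine space $\fX\subset\hT/W$ of dimension $\rk G$. It contains $\Omega$, and $R$ is its ring of complex polynomial functions.

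\begin{lemma}\label{poly} There is an $h\in R$ such that $h\geq0$ on $\fX$, $h\geq1$ on $\fX-\Omega$, and $\int h\,d\ST<1/2$.
\end{lemma}
\begin{proof} The map $\hT_c\to\fX$ is a local diffeomorphism at regular elements, so the boundary of $\Omega$ has $\ST$-measure zero. Thus there is a continuous $f\colon\fX\to[0,2]$, equal to $2$ outside $\Omega$, with $\int f^2d\ST<1/4$. Choose a Euclidean ball $|t|\leq a$ containing $\Omega$ in its interior, and a real polynomial $f_1$ sufficiently close to $f$ on this ball. Then $h=f_1^2+(|t|/a)^{2N}$ works for large $N$.
\end{proof}

For a place $y$ of $F_m$ outside $D$, the Satake isomorphism $f\mapsto T_y(f)$ identifies $R$, as an algebra with involution, with the spherical Hecke algebra at $y$. If $y$ has degree one, the value of $T_y(f)$ at the identity is $\int f\,d\Pl$, where $\Pl$ is the Plancherel measure on $\Omega$. By Macdonald's formula \cite{Macdonald},
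\begin{equation}\label{macdonald}
d\ST=Z_m\,d\Pl,\qquad Z_m(t)=\Bigl(\sum_{w\in W}q_m^{-l(w)}\Bigr)^{-1}\prod_\alpha(1-q_m^{-1}t^\alpha),
\end{equation}
the product being over all roots of $\hG$. Note that $Z_m\to1$ within a fixed finite dimensional subspace of $R$.

Let $\cH_m\subset L^2(G(F_m)\backslash G(\bA_m))$ be the subspace on which $K_m$ acts by $\theta_m$. The $T_y(f)$ act on $\cH_m$ as commuting bounded normal operators. Each $v\in\cH_m$ therefore has a \textsl{spectral measure} $\sigma_v$, of mass $\|v\|^2$, on the space of families $(t_y)_{y\notin D}$ of points of $\fX$. It is characterized by
$$\Bigl\langle\prod_yT_y(f_y)\,v,v\Bigr\rangle=\int\prod_yf_y(t_y)\,d\sigma_v$$
for all finite products. We call $(t_y)$ \textsl{tempered} if every $t_y$ lies in $\Omega$.

By the finiteness of ray class groups in degree zero, there is an $N_0\geq1$ such that $N_0(x_1-x_2)$ is the divisor of a function in $k(C)$ congruent to $1$ modulo $D$. For each proper standard Levi subgroup $M$ of $G$, fix a nonzero cocharacter $\xi_M$ of its center, and view it as a character of $\hT$. Let $\mathcal E\subset\fX^2$ be the set of pairs which have representatives $t,t'\in\hT$ with $\xi_M(t)^{N_0}=\xi_M(t')^{N_0}$ for some $M$. This set is closed, independent of $m$, and of $\ST^{\otimes2}$-measure zero.

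\begin{proposition}\label{spectral} Let $v\in\cH_m$. For $\sigma_v$-almost every $(t_y)$:
\begin{enumerate}
\item[\rm(i)] if $t_y\in\Omega$ for one $y$, then $(t_y)$ is tempered;
\item[\rm(ii)] if $v$ is orthogonal to $\cA_m$, then $(t_{x_1},t_{x_2})\in\mathcal E$.
\end{enumerate}
\end{proposition}
\begin{proof} By the spectral decomposition \cite{MW}, almost every $(t_y)$ is the family of Satake parameters of a cuspidal representation $\tau$, not necessarily unitary, of a standard Levi subgroup $M$. If $v\perp\cA_m$, we may take $M\neq G$. The representation induced from $\tau$ has a vector fixed by the principal congruence subgroup of level $D$. By the Iwasawa decomposition, the same is true of $\tau$. Hence the central character of $\tau$, composed with $\xi_M$, is an idele class character of conductor dividing $D$. Its value on a uniformizer at $y$ is $\xi_M(t_y)$, which proves (ii).

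Part (i) is a known consequence of the work of L.~and V.~Lafforgue (cf.\ \cite[\S1]{SaT}). An unramified twist of $\tau$ has central character of finite order. By \cite{VLafforgue}, there is thus a homomorphism from the Weil group of $(C-D)_{k_m}$ to $\widehat M\subset\hG$ whose Frobenius classes have semisimple parts $t_y$. Compose it with a faithful representation of $\hG$. By \cite[VII.6]{LLafforgue}, each irreducible constituent of the resulting Weil sheaf is pure of some real weight. The condition $t_y\in\Omega$ says that all of these weights vanish, and this does not depend on $y$.
\end{proof}

Let $\cM$ be the stack of $G$-bundles on $C$ trivialized along $D$, and let $\cB=[\cM/H]$. Then $\cB$ is smooth of dimension $d$. It has $|\pi_1(G)|$ connected components, all geometrically irreducible, and $\cB(k_m)=G(F_m)\backslash G(\bA_m)/K_m$. We shall use Harder's theorem on the support of cusp forms \cite{Harder} (see also \cite{SaT}): there is a quasi-compact open substack $\cB_0\subset\cB$ such that every element of $\cA_m$ is supported on $\cB_0(k_m)$. The substack does not depend on $m$. Indeed, once a bundle is more unstable than a bound depending only on $G$, $g$ and $\deg D$, the value of a form at that bundle equals one of its constant terms.

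\section{Rigid bundles}

Fix a split maximal torus and a Borel subgroup of $G$, and root vectors $e_\alpha\in\fg$. We take $p_0$ so large that the following hold as in characteristic zero. First, $\End(\fg)=k\oplus\fv$ as a $G$-module, where $\fv\supset\fg$ and no nonzero vector of $\fv$ is killed by all of the $e_\alpha$. Second, the Jordan decomposition, the separability of adjoint orbit maps and the Jacobson--Morozov theory are valid for $\fg$ and its Levi subalgebras (see \cite{Jantzen}).

Let $\fv_+\subset\fv$ be the sum of the weight spaces whose weights are sums, possibly empty, of positive roots. It is stable under the Borel subgroup and contains the Borel subalgebra. It contains no nonzero $G$-submodule, since such a submodule could only have the weight zero.

Let $\cB_S$ be the stack of $G$-bundles with Borel reductions at the points of $S$. Its dimension is
$$d_S=\tfrac12\bigl(\kappa\dim G-|S|\rk G\bigr),$$
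and there is a smooth representable surjection $\cB\to\cB_S$. For a geometric point $b$ of $\cB_S$ with underlying bundle $P$, let $\fv_b$ be the sheaf of sections of the associated bundle $\fv_P$ whose value at each $s\in S$ lies in the copy of $\fv_+$ given by the reduction. Define $\fg_b\subset\fv_b$ in the same way, using the Borel subalgebra.

\begin{definition} The point $b$ is \textsl{$c$-rigid} if $H^0(\fv_b(E))=0$ for every effective divisor $E$ of degree $c$. A point of $\cB$ is $c$-rigid if its image in $\cB_S$ is.
\end{definition}

This is an open condition, because the symmetric powers of $C$ are proper.

\begin{proposition}\label{dense} If $\kappa$ is large enough in terms of $c$ and the root system, the $c$-rigid points are dense in $\cB_S$.
\end{proposition}
\begin{proof} It is enough to find one such point in each component, and we work over $\bar k$. Each component of $\Bun_G$ contains bundles $P$ induced from the maximal torus, such that the line bundles $L_\mu$ associated to the weights $\mu$ of $\fv$ satisfy $|\deg L_\mu|\leq a$. Here $a$ depends only on the root system.

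Suppose first that $g>a+2c+1$, and choose the torus bundle general of its degree. Then $H^0(L_\mu(E))=0$ for all $\mu\neq0$ and all effective $E$ of degree $c$, since the line bundles for which this fails depend on at most $a+2c$ parameters. For a root $\alpha$, the kernels of the maps $H^1(L_\alpha)\to H^1(L_\alpha(E))$ sweep out a set of dimension at most $2c$, whereas $h^1(L_\alpha)\geq g-1-a>2c$. Choose $\xi_\alpha\in H^1(L_\alpha)$ outside this set. Since $\Bun_G$ is smooth, $P$ has a deformation over $\bar k[[t]]$ with Kodaira--Spencer class $\xi=\sum_\alpha\xi_\alpha e_\alpha$. We claim that its geometric generic fiber $P'$ satisfies $H^0(\fv_{P'}(E))=0$ for all $E$, so that it is $c$-rigid for any choice of reductions.

If not, then after a finite extension $\bar k[[z]]$, in which $t$ has valuation $e$, there are a relative divisor $E$ with special fiber $E_0$ and a section $\phi$ with nonzero reduction $\phi_0$. Modulo $z^e$ the deformation is trivial. There $\phi$ lies in the summand of weight zero, because the other summands have no sections on the special fiber. The obstruction to lifting $\phi$ modulo $z^{e+1}$ is then the sum of a class of weight zero and a nonzero multiple of $\xi\cdot\phi_0$. Hence $\xi_\alpha\cdot(e_\alpha\phi_0)=0$ in $\fv_\alpha\otimes H^1(L_\alpha(E_0))$ for every root $\alpha$. For some $\alpha$, the section $e_\alpha\phi_0$ has a nonzero coordinate in $H^0(\cO(E_0))$. If $E'$ is its divisor of zeros, then $\xi_\alpha$ dies in $H^1(L_\alpha(E'))$, a contradiction.

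Now suppose that $g\leq a+2c+1$, so that $|S|$ is large. The pairs $(E,[\phi])$ with $0\neq\phi\in H^0(\fv_P(E))$ form a variety of dimension at most $c+(a+c+1)\dim\fv$. Each $\phi$ vanishes at no more than $a+c$ points. If $\phi(s)\neq0$, the reductions at $s$ for which $\phi(s)$ lies in $\fv_+$ form a proper closed subset of the flag variety, as $\fv_+$ contains no nonzero submodule. Thus $P$ with general reductions is $c$-rigid as soon as $|S|-a-c>c+(a+c+1)\dim\fv$.
\end{proof}

Say that a Hecke operator $T=\prod_yT_y(f_y)$, viewed as a function, has \textsl{height at most $c$} if, for every element $\gamma$ of its support, the polar divisor of $\Ad\gamma$ has degree at most $c$.

\begin{lemma}\label{plancherel} A $c$-rigid point $b\in\cB(k_m)$ has trivial automorphism group scheme. Hence there is a unit vector $\delta_b\in\cH_m$, unique up to a scalar, supported on the double coset $b$. If $T$ has height at most $c$, then $\langle T\delta_b,\delta_b\rangle=T(1)$.
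\end{lemma}
\begin{proof} Let $\gamma$ be an automorphism of the generic fiber of the bundle which is regular at $S$ and preserves the reductions, and such that $\Ad\gamma$ has polar divisor $E$ of degree at most $c$. The component of $\Ad\gamma$ in $\fv$ is a section of $\fv_b(E)$, and so vanishes. Thus $\Ad\gamma$ is a scalar and $\gamma=1$. Together with $H^0(\fg_b)=0$, this gives the first statement. Unfolding writes $\langle T\delta_b,\delta_b\rangle$ as a sum over $G(F_m)$ in which only such $\gamma$ occur, and the term $\gamma=1$ is $T(1)$.
\end{proof}

Let $h$ be as in Lemma~\ref{poly} and $\Sigma$ as in Theorem~\ref{thm2}, and put
$$R_0=\{1,h,h^2\}\cup\{\chi_\lambda,\ |\chi_\lambda|^2:\lambda\in\Sigma\}\subset R.$$
Choose $c$ such that $T_y(f)T_{y'}(f')$ has height at most $c$ for all $f,f'\in R_0$ and all places $y\neq y'$ of degree one. Then choose $\kappa_0\geq2$ such that Proposition~\ref{dense} applies for $\kappa\geq\kappa_0$. Both choices depend only on the root system. From now on $\kappa\geq\kappa_0$, \textsl{rigid} means $c$-rigid, and we write $\sigma_b$ for $\sigma_{\delta_b}$.

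\begin{corollary}\label{low} Let $b\in\cB(k_m)$ be rigid.
\begin{enumerate}
\item[\rm(i)] For $f,f'\in R_0$ and places $y\neq y'$ of degree one outside $D$,
$$\int f(t_y)f'(t_{y'})\,d\sigma_b=\int f\,d\Pl\int f'\,d\Pl.$$
\item[\rm(ii)] The nontempered families have $\sigma_b$-measure $O(q_m^{-1})$, uniformly in $b$.
\end{enumerate}
\end{corollary}
\begin{proof} Part (i) is Lemma~\ref{plancherel}. It shows that the functions $h(t_y)$, for $y\in(C-D)(k_m)$, are uncorrelated, with bounded variance and with mean less than $1/2$ for large $m$. Their average therefore has variance $O(q_m^{-1})$. By Proposition~\ref{spectral}(i), this average is at least $1$ at almost every nontempered family. Now apply Chebyshev's inequality.
\end{proof}

To count cusp forms we also need to bound the nonrigid points without weighting them by their automorphisms. The dimension estimate below is a variant of the usual one for the global nilpotent cone (cf.\ \cite{Ginzburg}).

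\begin{proposition}\label{count} In any quasi-compact open substack of $\cB$, the number of isomorphism classes of nonrigid $k_m$-points is $O(q_m^{d-1})$.
\end{proposition}
\begin{proof} The fibers of $\cB\to\cB_S$ have $O(q_m^{d-d_S})$ points, so it suffices to prove the corresponding statement for $\cB_S$. We claim that the stack of pairs $(b,\phi)$ with $0\neq\phi\in H^0(\fg_b)$ has dimension less than $d_S$. Granting this, the nonrigid points with $h^0(\fg_b)=e$ form a stack of dimension less than $d_S-e$; for $e=0$ this is Proposition~\ref{dense}. Their automorphism groups have dimension at most $e$. So the inertia stack of the nonrigid locus has dimension less than $d_S$. The number of isomorphism classes is the weighted number of points of this inertia stack, and the proposition follows.

To prove the claim, note that invariant polynomials are constant on $\phi$. Hence the pointwise Jordan decomposition $\phi=\phi_s+\phi_n$ is a decomposition into global sections, and $\phi_s$ takes values in a single orbit. It defines a reduction of the bundle to a Levi subgroup $L$, under which $\phi_s$ becomes a central element of $\fl$ with centralizer $\fl$. Let $\fl=\bigoplus\fl_i$ be the Jacobson--Morozov grading for the orbit of the generic value of $\phi_n$, and let $Q\subset L$ be the parabolic subgroup with Lie algebra $\fl_{\geq0}$. Then $\phi_n$ defines a reduction to $Q$ at the generic point, and hence on all of $C$. Thus the sheaf $\fl_b$ of sections of $\fg_b$ with values in $\fl$ has a filtration by subbundles $F^i$ with generic fibers $\fl_{\geq i}$, and $\phi_n\in H^0(F^2)$.

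The Borel subalgebras containing $\phi_s$ form finitely many $Q$-orbits. Fix $L$, the nilpotent orbit, and one such $Q$-orbit for each point of $S$; there are finitely many choices in all. The deformations of the $Q$-bundle, the reductions and $\phi_n$ are governed by the complex $\ad\phi_n\colon F^0\to F^2$. This map is generically surjective, so the second hypercohomology vanishes. These objects therefore form a smooth stack of dimension
$$\chi(F^2)-\chi(F^0)=-\chi(\Gr_F^0)-\chi(\Gr_F^1).$$
At a point of $S$, choose a maximal torus common to $Q$ and the Borel subgroup. The colength of $\Gr^i_F$ in the bundle associated to $\fl_i$ is the number of roots of $\fl_i$ outside the Borel subalgebra. As $\fl_i$ and $\fl_{-i}$ are dual, Riemann--Roch gives
$$-\chi(\Gr_F^0)=\tfrac12\bigl(\kappa\dim\fl_0-|S|\rk G\bigr),\qquad-\chi(\Gr_F^1)-\chi(\Gr_F^{-1})=\kappa\dim\fl_1.$$
The map $\ad\phi_n\colon\Gr_F^{-1}\to\Gr_F^1$ is generically an isomorphism, so $-\chi(\Gr_F^1)\leq\frac12\kappa\dim\fl_1$. Finally $\dim\fl_0+\dim\fl_1=\dim G-n$, where $n>0$ is the dimension of the $G$-orbit of the generic value of $\phi$. The choice of $\phi_s$ adds $\dim Z(L)\leq\frac12(\dim G-\dim L)\leq n/2$ parameters. The total is at most $d_S-(\kappa-1)n/2<d_S$.
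\end{proof}

\section{Integrality of the moments}

The rigid locus of $\cB$ is an algebraic space. Fix a component of $\cB$ and a nonempty affine open subscheme $B$ of its rigid locus. For large $m$, define the probability measure
$$\sigma_m=\frac1{|B(k_m)|}\sum_{b\in B(k_m)}\sigma_b.$$
We regard functions on $\fX^r$ as functions of $(t_{x_1},\dots,t_{x_r})$. Put $\mathbf Z_m=\prod_iZ_m(t_{x_i})$, and for a tuple $\lambda$ of dominant weights put
$$M_\lambda(m)=\int\chi_\lambda\,\mathbf Z_m\,d\sigma_m.$$
The main result of this section is the following.

\begin{theorem}\label{integral} For every $\lambda$ there is a finite multiset $E_\lambda$ of complex numbers of absolute value $1$ such that
$$M_\lambda(m)=\sum_{\alpha\in E_\lambda}\alpha^m+o(1).$$
\end{theorem}

It is essential that no term of this sum carries a minus sign. The theorem allows us to discard both the weight and the nontempered spectrum.

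\begin{corollary}\label{truncate} We have $\int_{\Omega^r}\chi_\lambda\,d\sigma_m=\sum_{\alpha\in E_\lambda}\alpha^m+o(1)$.
\end{corollary}
\begin{proof} The function $|\chi_\lambda|^2\mathbf Z_m$ is a combination, with bounded coefficients, of a fixed finite set of characters. By the theorem, $\int|\chi_\lambda\mathbf Z_m|^2d\sigma_m$ is bounded. By Corollary~\ref{low}(ii) and the Cauchy--Schwarz inequality, the complement of $\Omega^r$ contributes $o(1)$ to $M_\lambda(m)$. On $\Omega^r$, the function $\mathbf Z_m$ tends uniformly to $1$.
\end{proof}

For a complex $K$, write $t_K$ for its trace function on $k_m$-points. We use the following form of the orthogonality relations (cf.\ \cite[Chapter 1]{Katz}).

\begin{lemma}\label{orth} Let $X$ be a variety over $k$, and let $K,K'\in{}^pD^{\leq0}(X)$ be mixed of weights $\leq0$. There is a finite multiset $E$ of numbers of absolute value $1$ with
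$$\sum_{x\in X(k_m)}t_K(x)\overline{t_{K'}(x)}=\sum_{\alpha\in E}\alpha^m+o(1).$$
\end{lemma}
\begin{proof} Suppose first that $K$ and $K'$ are perverse and pure of weight zero. By a theorem of Gabber, $\overline{t_{K'}}$ is the trace function of the Verdier dual $\mathbb DK'$. The group $H^i_c(X_{\bar k},K\otimes\mathbb DK')$ is dual to the geometric $\Ext^{-i}(K,K')$. It vanishes for $i>0$ and has weights $\leq i$. For $i=0$ it is pure of weight zero, because geometric semisimplicity makes $\Hom(K,K')$ dual to $\Hom(K',K)$. The trace formula now gives the lemma, with $E$ the eigenvalues on $H^0_c$. In particular, $t_K$ has bounded $\ell^2$-norm.

In general, ${}^pH^{-i}(K)$ has weights $\leq-i$ \cite[5.4.1]{BBD}. So $t_K$ differs from the trace function of the weight zero quotient of ${}^pH^0(K)$ by a signed sum of trace functions of pure perverse sheaves of negative weight. By the first case, these have $\ell^2$-norm $o(1)$. The same applies to $K'$.
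\end{proof}

Next we recall the Iwahori--Whittaker sheaves. Let $\Gr$ be the product of the affine Grassmannians of $G$ at $x_1,\dots,x_r$, and let $\IC_\lambda$ be the spherical intersection complex, normalized to have weight zero. Its trace function is $\varepsilon_\lambda T_\lambda$, where $T_\lambda=\prod_iT_{x_i}(\chi_{\lambda_i})$ and $\varepsilon_\lambda=(-1)^{\dim\operatorname{supp}\IC_\lambda}$. Since $G$ is adjoint, the half sum $\rho$ of the positive roots of $\hG$ is a coweight of $G$. Let $O_\lambda\subset\Gr$ be the orbit of the pro-unipotent radical of the Iwahori subgroup which is open in the Schubert variety of $(\lambda_1+\rho,\dots,\lambda_r+\rho)$. It is an affine space, and carries a rank one local system which is equivariant for a generic Artin--Schreier character. Let $\Delta_\lambda$ be its extension by zero, shifted and twisted to be perverse of weight zero. We need two results of \cite[\S3, in particular Theorem 3.9]{BGMRR}:
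\begin{enumerate}
\item[(a)] $\Delta_\lambda$ is \textsl{clean}, that is, it is also the $*$-extension from $O_\lambda$. In particular it is pure.
\item[(b)] The convolution $A_\lambda=\Delta_0*\IC_\lambda$ is geometrically isomorphic to $\Delta_\lambda$.
\end{enumerate}
Let $\varphi_\lambda$ be the trace function of $A_\lambda$. For $v\in\cH_m$, put
$$(\varphi_\lambda v)(\gamma)=\sum_{z\in\Gr(k_m)}\varphi_\lambda(z)\,v(\gamma z),\qquad\gamma\in G(\bA_m).$$

\begin{lemma}\label{weight} We have $\langle\varphi_\lambda v,\varphi_0v\rangle=\varepsilon_\lambda\int\chi_\lambda\mathbf Z_m\,d\sigma_v$.
\end{lemma}
\begin{proof} The complex $A_\lambda$ is pure of weight zero. By (b), $|\varphi_\lambda|^2$ equals $|O_\lambda(k_m)|^{-1}$ on $O_\lambda(k_m)$ and vanishes elsewhere. Thus the functions $\varphi_\lambda=\varepsilon_\lambda\varphi_0*T_\lambda$ are orthonormal. Let $Z\in R^{\otimes r}$ be the Satake transform of the spherical function $\varphi_0^**\varphi_0$. Then, for every $\lambda$,
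$$\int\chi_\lambda Z\,d\Pl^{\otimes r}=\langle\varphi_0*T_\lambda,\varphi_0\rangle=\int\chi_\lambda\,d\ST^{\otimes r}.$$
By \eqref{macdonald}, $Z=\mathbf Z_m$. It remains to note that $\langle\varphi_\lambda v,\varphi_0v\rangle=\varepsilon_\lambda\langle(\varphi_0^**\varphi_0*T_\lambda)v,v\rangle$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{integral}] If $\sum_i\lambda_i$ is not in the root lattice of $\hG$, the Hecke operator with Satake transform $\chi_\lambda\mathbf Z_m$ moves every component of $\cB$ to a different one, and $M_\lambda(m)=0$. Otherwise $\varepsilon_\lambda=1$, which we now assume.

Let $\widetilde B\subset\cM$ be the preimage of $B$. It is an $H$-torsor over $B$, so the map
$$j\colon\widetilde B\times H\to\cM\times\widetilde B,\qquad j(\tilde b,u)=(\tilde bu,\tilde b),$$
is a locally closed immersion. Put $n=d+2\dim H$ and $\cP=j_!\cL[n](n/2)$. This complex lies in ${}^pD^{\leq0}$ and has weights $\leq0$. If $\tilde b\in\widetilde B(k_m)$ lies over $b$, then $t_{\cP}(\,\cdot\,,\tilde b)$ is a multiple of $\delta_b$, with squared norm $q_m^{-n}|H(k_m)|$ on the groupoid $\cM(k_m)$.

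Let $Y\subset\Gr$ be a finite union of Schubert varieties containing $O_0$ and $O_\lambda$. Let $\cM'\to\cM$ classify trivializations along $N(x_1+\dots+x_r)$. It is a torsor under a smooth connected group $J$, of dimension $\nu$ say. For large $N$, modification at the $x_i$ defines a morphism $a\colon\cM'\times Y\to\cM$. The map $(a,\mathrm{pr}_Y)\colon\cM'\times Y\to\cM\times Y$ is smooth of relative dimension $\nu$, as one sees by lifting $Y$ locally to the loop group. On $\cM'\times Y\times\widetilde B$, consider
$$\widetilde K_\lambda=(a\times\mathrm{id})^*\cP\otimes A_\lambda\,[\nu](\nu/2).$$
It is the normalized smooth pullback of $\cP\boxtimes A_\lambda$. Hence it lies in ${}^pD^{\leq0}$ and has weights $\leq0$. By (a), (b) and smooth base change, it is the $*$-extension of its restriction to $\cM'\times O_\lambda\times\widetilde B$. Let $K_\lambda$ be its direct image on $\cM'\times\widetilde B$. Since $Y$ is proper, $K_\lambda$ has weights $\leq0$. Since $O_\lambda$ is affine, Artin's theorem \cite[4.1.1]{BBD} shows that $K_\lambda\in{}^pD^{\leq0}$. Define $K_0$ in the same way.

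The stalks of $K_\lambda$ and $K_0$ vanish outside the preimage $X\subset\cM'\times\widetilde B$ of a quasi-compact open substack of $\cM$ which does not depend on $N$. For large $N$, $X$ is a quasi-projective scheme. By Lang's theorem, each $b\in B(k_m)$ has $|H(k_m)|$ preimages in $\widetilde B(k_m)$. Therefore
$$\sum_{x\in X(k_m)}t_{K_\lambda}(x)\overline{t_{K_0}(x)}=\frac{|J(k_m)|\,|H(k_m)|^2}{q_m^{\nu+n}}\sum_{b\in B(k_m)}\langle\varphi_\lambda\delta_b,\varphi_0\delta_b\rangle.$$
By Lemma~\ref{weight} and the Lang--Weil estimate, the right side is $(1+o(1))M_\lambda(m)$. Lemma~\ref{orth} applies to the left side, and the theorem follows.
\end{proof}

\section{Rigidity of the Sato--Tate measure}

We begin with the case $r=1$ of Theorem~\ref{thm2}. Identify measures on $\Omega$ with $W$-invariant measures on $\hT_c$. Then $\ST=|W|^{-1}\Theta\,dt$, where $dt$ is the Haar probability measure and $\Theta=\prod_\alpha(1-t^\alpha)\geq0$. Let $\Lambda$ be the weight lattice of $\hG$. For a probability measure $\mu$ on $\Omega$ and $\xi\in\Lambda$, put
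$$c_\mu(\xi)=|W|\int t^\xi\,d\mu=\int\sum_{w\in W}t^{w\xi}\,d\mu,\qquad c_0(\xi)=\int t^\xi\,\Theta\,dt.$$
We call $\mu$ \textsl{integral} if every $\int\chi_\lambda\,d\mu$ is an integer. In that case $c_\mu$ takes integer values. Let $\Xi=-\Xi$ be the finite support of $c_0$, and let
$$\Lambda_\mu=\{\eta\in\Lambda:c_\mu(\eta)=\pm|W|\}.$$
Thus $\eta\in\Lambda_\mu$ if and only if $t^\eta$ is $\mu$-almost everywhere equal to a constant $\epsilon(\eta)=\pm1$. It follows that $\Lambda_\mu$ is a $W$-stable subgroup, that $\epsilon$ is a character of it, and that
\begin{equation}\label{periodic}
c_\mu(\eta+\xi)=\epsilon(\eta)c_\mu(\xi)\qquad(\eta\in\Lambda_\mu,\ \xi\in\Lambda).
\end{equation}

\begin{lemma}\label{dominated} Let $P$ be a measurable function on $\hT_c$ with integer Fourier coefficients and $|P|\leq\Theta$. Then $P=0$ or $P=\pm t^\zeta\Theta$ for some $\zeta\in\Lambda$.
\end{lemma}
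\begin{proof} By Parseval's identity, $P\in\bZ[\Lambda]$. An element of $\bZ[\Lambda]$ which vanishes on the kernel of $\alpha$ in $\hT_c$ is divisible by $1-t^\alpha$. We may thus divide $P$ by the factors of $\Theta$ one at a time, the inequality being preserved at each step by continuity. This gives $P=\Theta P'$ with $P'\in\bZ[\Lambda]$ and $|P'|\leq1$. By Parseval's identity again, $P'$ is zero or, up to sign, a monomial.
\end{proof}

\begin{proposition}\label{dichotomy} There is a finite set $\Sigma_1$ of nonzero dominant weights with the following property. If $\mu$ is an integral probability measure on $\Omega$ and $\int\chi_\lambda\,d\mu=0$ for all $\lambda\in\Sigma_1$, then either $\mu=\ST$, or $\mu$ is supported on finitely many regular elements of finite order.
\end{proposition}
\begin{proof} We first show that, if $\Sigma_1$ is large enough, then $c_\mu$ is supported on $\Lambda_\mu+\Xi$. Otherwise there are integral measures $\mu_j$ converging weakly to $\ST$, and $\xi_j\notin\Lambda_{\mu_j}+\Xi$ with $c_{\mu_j}(\xi_j)\neq0$. Along a subsequence, the complex measures $|W|t^{\xi_j}\mu_j$ converge weakly. The limit is dominated by $\Theta\,dt$, so it equals $P\,dt$ with $|P|\leq\Theta$. Its Fourier coefficients are limits of integers, and its constant term is $\lim c_{\mu_j}(\xi_j)\neq0$. By Lemma~\ref{dominated}, $P=\pm t^\zeta\Theta$ with $\zeta\in\Xi$. The integers $c_{\mu_j}(\xi_j-\zeta)$ then converge to $\pm|W|$. Hence $\xi_j-\zeta\in\Lambda_{\mu_j}$ for large $j$, a contradiction.

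Enlarge $\Sigma_1$ so that the hypothesis also forces $c_\mu=c_0$ on $\Xi+\Xi$. As $|c_0(\xi)|<|W|$ for $\xi\neq0$, we get $\Lambda_\mu\cap(\Xi+\Xi)=\{0\}$. The sets $\eta+\Xi$, $\eta\in\Lambda_\mu$, are therefore disjoint, and \eqref{periodic} gives
$$c_\mu(\xi)=\sum_{\eta\in\Lambda_\mu}\epsilon(\eta)\,c_0(\xi-\eta).$$
In other words, $\mu=|W|^{-1}\Theta\,\mu'$, where $\mu'$ is the invariant probability measure on the coset $\{t:t^\eta=\epsilon(\eta)\text{ for all }\eta\in\Lambda_\mu\}$. If $\Lambda_\mu=0$, then $\mu=\ST$. If not, $\Lambda_\mu$ has finite index, because $W$ acts irreducibly on $\Lambda\otimes\mathbb Q$. The coset then consists of finitely many elements of finite order, and $\Theta$ vanishes at those which are not regular.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm2}] Let $\Sigma$ consist of $\Sigma_1$ and the highest weights of the finitely many irreducible representations of dimension $\dim\hG$.

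Suppose that $r=1$ and that the second alternative of Proposition~\ref{dichotomy} holds. Choose $N\geq1$ with $t^N=1$ on the support of $\mu$. By Weyl's character formula,
$$\chi_{(N-1)\rho}(t)=\frac{\sum_w(-1)^{l(w)}t^{Nw\rho}}{\sum_w(-1)^{l(w)}t^{w\rho}}$$
vanishes on this support. On the other hand, $|\chi_{(N-1)\rho}|^2$ is a sum of irreducible characters, one of which is trivial. By (i), its integral is at least $1$. This contradiction shows that $\mu=\ST$.

Now let $r\geq2$. By induction, $(t_1,\dots,t_{r-1})$ has distribution $\ST^{\otimes(r-1)}$ and $t_r$ has distribution $\ST$. Suppose that $\int\chi_\lambda\,d\mu\neq0$ for some $\lambda\neq0$, and write $\lambda=(\lambda',\lambda_r)$. Then $\lambda_i\neq0$ for some $i<r$. Two unit vectors of $L^2(\mu)$ whose inner product is a nonzero integer are proportional. Hence $|\chi_{\lambda'}|=|\chi_{\lambda_r}(t_r)|$ almost everywhere. Let $\chi_{\ad}$ be the adjoint character. The adjoint representation occurs in $V\otimes V^*$ for every nontrivial irreducible $V$, so
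$$\int\chi_{\ad}(t_i)\,|\chi_{\lambda_r}(t_r)|^2d\mu=\int\chi_{\ad}(t_i)\,|\chi_{\lambda'}|^2d\mu\geq1.$$
Thus $\int\chi_{\ad}(t_i)\chi_\eta(t_r)\,d\mu\neq0$ for some dominant weight $\eta$. As before, $|\chi_{\ad}(t_i)|=|\chi_\eta(t_r)|$ almost everywhere. Comparing essential suprema gives $\chi_\eta(1)=\dim\hG$. So both highest weights lie in $\Sigma$, contradicting (ii). Therefore $\mu$ has the same moments as $\ST^{\otimes r}$.
\end{proof}

We return to the measures $\sigma_m$ of Section 3.

\begin{corollary}\label{limit} The distribution of $(t_{x_1},\dots,t_{x_r})$ under $\sigma_m$ converges weakly to $\ST^{\otimes r}$.
\end{corollary}
\begin{proof} The union of the $E_\lambda$ is countable. By Dirichlet's approximation theorem and a diagonal argument, there is a sequence $m_j\to\infty$ with $\alpha^{m_j}\to1$ for each of its elements $\alpha$. By Corollary~\ref{low}(ii), $\sigma_m(\Omega^r)\to1$. After passing to a subsequence, the distributions in question converge to a probability measure $\mu$ on $\Omega^r$. Corollary~\ref{truncate} gives $\int\chi_\lambda\,d\mu=|E_\lambda|$, so $\mu$ satisfies hypothesis (i) of Theorem~\ref{thm2}.

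Let $\lambda$ be as in hypothesis (ii). By Corollary~\ref{low}(i) and \eqref{macdonald}, $\int\chi_\lambda\,d\sigma_m\to0$ and $\int|\chi_\lambda|^2d\sigma_m$ is bounded. By the Cauchy--Schwarz inequality, the complement of $\Omega^r$ contributes $o(1)$ to the first integral. Thus $\int\chi_\lambda\,d\mu=0$.

Theorem~\ref{thm2} now shows that $\mu=\ST^{\otimes r}$, so that $E_\lambda$ is empty for all $\lambda\neq0$. By Corollary~\ref{truncate}, $\int_{\Omega^r}\chi_\lambda\,d\sigma_m\to0$ along the full sequence of integers $m$, as required.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm1}] Choose an open set $B$ as in Section 3 in each component of $\cB$, and let $B'$ be their union. We may assume that $B'\subset\cB_0$. The measure $\sigma'_m=\sum_{b\in B'(k_m)}\sigma_b$ has mass $(|\pi_1(G)|+o(1))q_m^d$. Let $\Pi$ be the orthogonal projection of $\cH_m$ onto $\cA_m$. It commutes with the Hecke operators, so $\sigma_b=\sigma_{\Pi\delta_b}+\sigma_{(1-\Pi)\delta_b}$. By Proposition~\ref{spectral}(ii), the second summand is carried by the set where $(t_{x_1},t_{x_2})\in\mathcal E$. As $\mathcal E$ is closed and has $\ST^{\otimes2}$-measure zero, Corollary~\ref{limit} gives
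\begin{equation}\label{eisenstein}
\sum_{b\in B'(k_m)}\|(1-\Pi)\delta_b\|^2=o(q_m^d).
\end{equation}

Extend the $\delta_b$, $b\in B'(k_m)$, to an orthonormal basis $\{v\}$ of the space of elements of $\cH_m$ supported on $\cB_0(k_m)$. Each isomorphism class contributes at most one dimension. By Proposition~\ref{count} and the density of $B'$ in the rigid locus, only $O(q_m^{d-1})$ vectors have been added. Since this space contains $\cA_m$, we have $\sum_v|\langle v,f\rangle|^2=1$ for every $f\in\cF_m$. Hence $\sum_v\sigma_{\Pi v}$ is the counting measure of the families $(t_y(f))_y$, $f\in\cF_m$. By \eqref{eisenstein}, this counting measure differs from $\sigma'_m$ by $o(q_m^d)$ in total variation. Part (i) now follows by comparing masses and using Corollary~\ref{low}(ii), and part (ii) follows from Corollary~\ref{limit}.
\end{proof}

\end{document}
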